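\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.3in]{geometry}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Out}{\mathrm{OutDer}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
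\newcommand{\dcon}{d_{\mathrm{con}}}
\newcommand{\dcut}{d_{\mathrm{cut}}}
\newcommand{\dpr}{d_{\mathrm{pr}}}
\newcommand{\ol}{\overline}
\newcommand{\lra}{\longrightarrow}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\newtheorem{question}[theorem]{Question}

\title{On automorphisms and deformations of the Torelli Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the deformation complex of the relative completion of the mapping class group of a closed surface, in a stable range, in terms of Kontsevich's graph complex. In particular, in this range the outer derivations of its Lie algebra form the Grothendieck--Teichm\"uller Lie algebra.
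\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma_g$ be the mapping class group of a closed oriented surface $\Sigma_g$ of genus $g\geq 3$. Its \emph{relative completion}, taken with respect to the action on $H=H^1(\Sigma_g;\bQ)$, is an extension of $\mathbf{Sp}_{2g}$ by a pro-unipotent group. By work of Hain \cite{Hain}, its Lie algebra is the completion of a weight-graded Lie algebra $\fg_g=\fsp_{2g}\ltimes\fu_g$, and the rational graded Lie algebra $\ft_g$ of the lower central series of the Torelli group is a central extension of $\fu_g$ by $\bQ$.

The group $\Gamma_g$ has just one non-trivial outer automorphism \cite{Ivanov}, but its completions have many, because Galois groups act on them. A problem going back to Grothendieck \cite{Esquisse} and Drinfeld \cite{Drinfeld} asks whether these are exactly the ones given by the Grothendieck--Teichm\"uller group. We answer it for the relative completion in a stable range. Write $\grt=\bQ\ltimes\grt_1$ for the graded Grothendieck--Teichm\"uller Lie algebra, where the Lie words of length $n$ are given weight $2n$ and $\bQ$ acts through the grading.

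\begin{atheorem}\label{thm:A}
The graded Lie algebra $\Out(\fg_g)$ of outer derivations of $\fg_g$ is isomorphic to $\grt$ in weight $\leq \frac g6-5$.
\end{atheorem}

In the same range we show that $\Out(\fu_g)\cong\fsp_{2g}\times\grt$. We also treat $\ft_g$, and the analogue $\fu_g^1$ of $\fu_g$ for a surface with a marked point (see Corollary \ref{cor:variants}).

\begin{remark*}\
\begin{enumerate}[(i)]
\item The problem has mostly been studied for profinite completions, where it is solved in genus $0$ \cite{HS,HMM} and for the torus with two marked points \cite{MN}. In higher genus $\widehat{\mathrm{GT}}$ is known to act \cite{Boggi,LNS}. Boggi \cite{Boggi} shows that it gives those outer automorphisms of the congruence completion which preserve, up to conjugacy, the closed subgroup generated by a non-separating Dehn twist. Theorem \ref{thm:A} has no such hypothesis, nor does it ask that derivations be compatible with the action on $\pi_1(\Sigma_g)$.
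\item In the pro-unipotent setting, Galois theory and Hodge theory produce derivations of the image of the Johnson homomorphism \cite[Section 1.5]{HainJohnson}, the first of which is made explicit in \cite{MSS}. The higher genus Grothendieck--Teichm\"uller Lie algebras of \cite{Felder,FNW} consist of symmetries of the configuration spaces of $\Sigma_g$, among which $\fu_g$ itself occurs; see also \cite{NW}. We know of no earlier upper bound for the derivations of $\fu_g$.
\item By the recent proof of the Deligne--Drinfeld conjecture \cite{OpenAI,WillwacherDD}, the positive part of $\Out(\fg_g)$ is free in our range, on one generator in each of the weights $6,10,14,\ldots$. Our arguments do not use this.
\end{enumerate}
\end{remark*}

Outer derivations are the first cohomology of a deformation complex, and we determine its higher cohomology too. Let $A$ and $B$ be the commutative algebras quadratic dual to $\fu_g$ and $\fu^1_g$. The complex in question is $\Def(\fu_g)=A\otimes\fu_g$, which stably computes Lie algebra cohomology with adjoint coefficients (Lemma \ref{lem:def} says this precisely). The algebra $B$ models the universal curve, and has an Euler class $e\in B^2$ and a fibre integration $\epsilon\colon B\to A$.

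Let $\GC_2^{\geq2}$ be Kontsevich's complex of connected simple graphs whose vertices are at least bivalent. It has a differential $\delta$ which splits a vertex, and a second operator $\nabla$ which adds an edge \cite{MW,KWZ}. Let
\[\cK\subset\big(B\otimes\GC_2^{\geq 2},\ \delta+e\nabla\big)\]
be the subcomplex in which the coefficient of each polygon lies in $\ker(\epsilon)$. If $G$ has $n$ vertices, $i$ edges and loop order $\ell=i-n+1$, we give $b\otimes G$ degree $|b|+2n-2-i$ and weight $2\ell-|b|$.

\begin{atheorem}\label{thm:B}
Let $k\geq0$, $k+w\geq2$ and $g\geq6(w+2k+3)$. Then there is an isomorphism of $\mathbf{Sp}_{2g}$-representations between the weight $w$ parts
\[H^k(\Def(\fu_g))_w\cong H^{k-1}(\cK)_w.\]
\end{atheorem}

\begin{remark*}\
\begin{enumerate}[(i)]
\item For $k=2$ the answer is the sum of $\Lambda^3H\otimes\grt_1$ and a subspace of $H^1(\GC_2)$ with trivial action (Corollary \ref{cor:low}). Thus the Drinfeld--Kontsevich conjecture $H^1(\GC_2)=0$ implies that there are no equivariant deformation classes in this range.
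\item Graph complexes with an additional differential also govern deformations of the Frobenius properad \cite{CMW}. What is needed here is a computation with coefficients in \emph{all} invariant tensors on a Frobenius algebra, connected or not.
\end{enumerate}
\end{remark*}

\noindent\textbf{Outline of proofs.} The proof of Theorem \ref{thm:B} has three steps, which we describe without ranges.
\begin{enumerate}[(1)]
\item \emph{Use Koszulness to pass to Frobenius algebras.} Kupers--Randal-Williams \cite{KRW} and Felder--Naef--Willwacher \cite{FNW} have shown that $\fu_g$ is stably Koszul, so $\Def(\fu_g)$ is dual to the cotangent complex of $A$. Up to an exterior factor, $A$ is the coordinate ring of the space of Frobenius algebra structures on $H^*(\Sigma_g;\bQ)$, and $B$ is the universal such algebra.
\item \emph{Describe the cotangent complex by decorated graphs.} This coordinate ring has a resolution by graphs. After linearising, the trees give the cyclic Harrison complex of $B$ over $A$, and the remaining graphs give a complex of graphs with one element of $B$ at each vertex.
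\item \emph{Colour the vertices.} By a theorem of Looijenga, the invariants in a tensor power of $B$ have a basis indexed by partitions of the tensor factors. An invariant cochain is therefore a graph with coloured vertices. Subdividing the edges which join different colours contracts the part with more than one colour. This removes the trees, and what is left is $\cK$.
\end{enumerate}
For Theorem \ref{thm:A} we combine the case $k=1$ with Willwacher's theorem $H^0(\GC_2)\cong\grt_1$, and identify the bracket by letting $\GC_2$ act on the resolution of Step (2).

\section{Preliminaries}

\begin{notation}
We work over $\bQ$ and assume $g\geq6$. Objects have a cohomological \emph{degree}, which is subject to the Koszul sign rule, and a \emph{weight}, which is not. We write $\Sp=\mathbf{Sp}_{2g}$, and $V_\lambda$ for its irreducible representations. All choices of lifts are made equivariantly. We abbreviate $\fu=\fu_g$ and $\fu^1=\fu_g^1$, and write $\fu(m)$ for the part of weight $m$.
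\end{notation}

\subsection{The Torelli Lie algebra}
We use the following results of Hain \cite{Hain}. The Lie algebra $\fu$ is generated by $\fu(1)=V_{1^3}$, and its relations are the complement of the unique copy of $V_{2^2}$ in $\Lambda^2V_{1^3}$. The Lie algebra $\fu^1$ is also quadratically presented, and is an extension
\begin{equation}\label{eq:birman}
0\lra\fp\lra\fu^1\lra\fu\lra0
\end{equation}
by the graded Lie algebra $\fp$ of $\pi_1(\Sigma_g)$. The resulting map $\fu(1)\to\Out(\fp)$ is the Johnson homomorphism, and is non-zero. We have $H^*(\fp)=H^*(\Sigma_g;\bQ)$, with weight equal to degree.

The quadratic duals are the diagonal parts of Lie algebra cohomology,
\[A=\bigoplus_kH^k(\fu)_k=\Lambda^*(V_{1^3})/(V_{2^2}),\qquad B=\bigoplus_kH^k(\fu^1)_k.\]
They are quotients of the Chevalley--Eilenberg algebras $C^*(\fu)$ and $C^*(\fu^1)$, and their weight equals their degree.

\begin{theorem}[{\cite[Theorem 3.3]{KRW}, \cite{FNW}}]\label{thm:koszul}
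The map $C^*(\fu)\to A$ is a quasi-isomorphism in weight $\leq\frac g3$.
\end{theorem}

\subsection{The deformation complex}
Let $\Def(\fu)^k_w=A^k\otimes\fu(k+w)$, with differential the bracket with the canonical element of $A^1\otimes\fu(1)$.

\begin{lemma}\label{lem:def}
The group $H^0(\Def(\fu))$ is the centre of $\fu$, and $H^1(\Def(\fu))=\Out(\fu)$. If $k+w<N\leq w+\frac g3$ then $H^k(\Def(\fu))_w\cong H^k\big(\fu;\fu/\fu({>}N)\big)_w$.
\end{lemma}

\begin{proof}
The spaces $A^1$ and $A^2$ are dual to the generators and relations of $\fu$, which gives the first sentence. For the second, filter the coefficients by weight. The cochains of weight $w$ only involve $C^*(\fu)$ in weight $\leq N-w$, where Theorem \ref{thm:koszul} allows us to replace it by $A$. The resulting complex agrees with $\Def(\fu)_w$ in degrees $\leq k+1$.
\end{proof}

\subsection{Graph complexes}\label{sec:graphs}
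Graphs have no edge joining a vertex to itself. They are oriented by an ordering of their edges up to even permutations, so those with a multiple edge are zero. The \emph{valence} of a vertex is its number of edges, and a \emph{leaf} is a vertex of valence $1$.

Let $S\to P$ be a map of commutative algebras, and $\Delta\in P\otimes_SP$ a symmetric element of degree $2$. The $S$-algebra of \emph{graphs decorated by $P$} is
\[\cF(P)=\bigoplus_{n\geq0}\big(P^{\otimes_Sn}\otimes\Lambda^*[\omega_{vv'}\mid1\leq v<v'\leq n]\big)_{\mathfrak S_n},\]
with product given by disjoint union. Each edge $\omega_{vv'}=\omega_{v'v}$ has degree $1$, and each vertex contributes $-2$ to the degree. The differential is $d=\dcut+\dcon$, where
\[\dcut=\sum_{v<v'}\Delta_{vv'}\frac{\partial}{\partial\omega_{vv'}},\qquad \dcon=-\sum_{v<v'}m_{vv'}\frac{\partial}{\partial\omega_{vv'}},\]
and $m_{vv'}$ merges two vertices and multiplies their decorations. The terms of $d^2$ cancel in pairs on exchanging the order in which two edges are used. The exception is when a contraction makes two edges parallel, and then the two ways of first cutting one of these cancel. The weight of a decorated graph is its degree plus its number of edges, and $d$ preserves it.

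We regard $\GC_2^{\geq2}$ as the finitely supported functions $\gamma$ on isomorphism classes of oriented connected graphs with all valences $\geq2$ which change sign with the orientation, extended by zero to other graphs. Then $\delta$ and $\nabla$ are dual to contracting and deleting an edge, with the signs above. The functions supported on graphs with all valences $\geq3$ form a dg Lie algebra $\GC_2$, which is preserved by $\nabla$. A polygon is non-zero exactly when it has $4j+1$ edges for some $j\geq1$, and then has degree $4j-1$.

\begin{theorem}[Willwacher {\cite[Theorem 1.1, Proposition 3.4]{Willwacher}}]\label{thm:willwacher}
The cohomology of $(\GC_2^{\geq2},\delta)$ is the sum of $H^*(\GC_2)$ and the span of the polygons. We have $H^{<0}(\GC_2)=0$, and $H^0(\GC_2)\cong\grt_1$ as Lie algebras, with loop order corresponding to word length.
\end{theorem}

\section{The universal Frobenius algebra}

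In this section we give $A$ and $B$ a modular interpretation, and use it to find the invariants in the tensor powers of $B$.

\subsection{Frobenius structures}
Write $\cH=H^*(\Sigma_g;\bQ)=\bQ1\oplus\ol\cH$, where $\ol\cH=H\oplus\bQ\nu$ and $\int\nu=1$. Put $\langle x,y\rangle=\int xy$, and let $a_1,b_1,\ldots,a_g,b_g$ be a symplectic basis of $H$. The diagonal class
\[\Delta=\sum\Delta'\otimes\Delta''=1\otimes\nu+\nu\otimes1+\Delta^H,\qquad\Delta^H\in H\otimes H,\]
is characterised by $\sum\langle x,\Delta'\rangle\Delta''=x$.

\begin{definition}
A \emph{Frobenius structure} over a commutative algebra $S$ is a commutative $S$-algebra structure on $S\otimes\cH$ with unit $1$, such that $\langle xy,z\rangle=\langle x,yz\rangle$. Its \emph{trace} is $\epsilon=\langle-,1\rangle$.
\end{definition}

Such a structure is determined by the graded symmetric expressions $\kappa(x,y,z)=\epsilon(xyz)$ for $x,y,z\in\ol\cH$, since $\kappa(x,y,1)=\langle x,y\rangle$. Associativity says that
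\begin{equation}\label{eq:assoc}
\sum\kappa(x,y,\Delta')\,\kappa(\Delta'',z,t)\quad\text{is graded symmetric in }x,y,z,t\in\ol\cH.
\end{equation}
Thus Frobenius structures are classified by maps out of the algebra $\tilde A$ with these generators and relations. We have $\tilde A^1=\Lambda^3H=V_{1^3}\oplus H$.

\begin{lemma}\label{lem:normal}
Let $S$ be non-negatively graded with $S^0=\bQ$. Let $T$ be a commutative $S$-algebra which is free as a module, with an algebra isomorphism $\bQ\otimes_ST\cong\cH$. Then there is a unique $S$-linear map $\epsilon\colon T\to S$ of degree $-2$ lifting $\int$, and any lift $H\to T^1$ extends to an identification of $T$ with a Frobenius structure over $S$ with trace $\epsilon$.
\end{lemma}

\begin{proof}
Lift $\nu$, to obtain a basis. For degree reasons $\epsilon$ must be the coefficient of $\nu$, and $\epsilon(ab)=\langle a,b\rangle$ for $a,b\in H$. Add an element of $S^1\otimes H$ to $\nu$ to make it orthogonal to $H$, and then subtract $\frac12\epsilon(\nu^2)$ to make it isotropic.
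\end{proof}

\subsection{Relation to the Torelli Lie algebra}
The map $H^*(\fu^1)\to H^*(\fp)=\cH$ is onto in degree $1$, hence in all degrees. The Hochschild--Serre spectral sequence of \eqref{eq:birman} therefore collapses, and $B$ is a free $A$-module with $\bQ\otimes_AB=\cH$. By Lemma \ref{lem:normal}, we may identify $B$ with a Frobenius structure on $A\otimes\cH$.

\begin{proposition}\label{prop:universal}
There is an isomorphism $\tilde A\cong A\otimes\Lambda^*H$ under which $B$ is classified by the projection to $A$.
\end{proposition}

\begin{proof}
We first show that $\tilde A$ is generated in degree $1$. Given basis vectors $z,t\in\ol\cH$, choose $j$ such that $a_j$ and $b_j$ are orthogonal to both. Comparing \eqref{eq:assoc} for $(a_j,b_j,z,t)$ and $(a_j,z,b_j,t)$ gives, modulo decomposables,
\[\kappa(\nu,z,t)+\langle z,t\rangle\,\kappa(\nu,a_j,b_j)\equiv0.\]
So $\kappa(\nu,z,t)\equiv0$ if $\langle z,t\rangle=0$. Also any two of the $g\geq3$ elements $\kappa(\nu,a_j,b_j)$ have decomposable sum, so each is decomposable.

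Next, \eqref{eq:assoc} for $(a_1,a_2,a_1,a_2)$ gives $\sum_{j\geq3}\kappa(a_1,a_2,a_j)\kappa(a_1,a_2,b_j)=0$. The left side is a non-zero highest weight vector for $V_{2^2}\subset\Lambda^2V_{1^3}$. We obtain a surjection $A\otimes\Lambda^*H\to\tilde A$.

The map $\tilde A\to A$ classifying $B$ is non-zero in degree $1$. Otherwise $B\cong A\otimes\cH$ as algebras, so \eqref{eq:birman} would be a product by quadratic duality, and the Johnson homomorphism would vanish. By Schur's lemma this map kills $H$, and after rescaling it is the identity on $V_{1^3}$.

Finally, write $s(a)$ for the generators of $\Lambda^*H$, and apply Lemma \ref{lem:normal} to $B\otimes\Lambda^*H$ with the lift $a\mapsto a+s(a)$. The resulting map $\tilde A\to A\otimes\Lambda^*H$ sends
\[\kappa(a,b,c)\longmapsto\epsilon(abc)+s(a)\langle b,c\rangle+s(b)\langle c,a\rangle+s(c)\langle a,b\rangle.\]
It is onto in degree $1$, and hence onto. As $A\otimes\Lambda^*H$ is finite-dimensional, both surjections are isomorphisms.
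\end{proof}

\subsection{Invariants}
Tensor powers of $B$ are always taken over $A$, and we identify them with their $A$-linear duals using $\epsilon$. For a non-empty finite set $I$ let $\Delta_I\colon B\to B^{\otimes I}$ be adjoint to multiplication. Put $e=\sum\Delta'\Delta''\in B^2$ and $\kappa_j=\epsilon(e^{j+1})$, and note that $\epsilon(e)=\chi\coloneqq2-2g$.

We use the standard identities in a commutative Frobenius algebra. The maps $\Delta_I$ are the iterates of the coproduct $b\mapsto(b\otimes1)\Delta$, which has counit $\epsilon$. Multiplying a factor of $\Delta_I(b)$ with a factor of $\Delta_J(b')$ gives an iterated coproduct of $bb'$, and multiplying two factors of $\Delta_I(b)$ gives an iterated coproduct of $eb$. Finally,
\begin{equation}\label{eq:euler}
\Delta_{vv'}\cdot\Delta_I(b)=\Delta_I(eb)\quad\text{for distinct }v,v'\in I.
\end{equation}

Let $\Pi(I)$ be the free $\bQ[\kappa_1,\kappa_2,\ldots]$-module on the partitions of $I$ into non-empty blocks $\beta$, each labelled by an integer $j_\beta\geq0$. Send such a partition to $\bigotimes_\beta\Delta_\beta(e^{j_\beta})\in B^{\otimes I}$, and grade $\Pi(I)$ accordingly. Surjectivity in the next statement is a form of the contraction formula of Kawazumi--Morita \cite{KM}.

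\begin{proposition}\label{prop:invariants}
The map $\Pi(I)\to(B^{\otimes I})^{\Sp}$ is an isomorphism in degrees $\leq\frac{2g-2}3$.
\end{proposition}

\begin{proof}
The algebra $A$ is generated by the $\epsilon(xyz)$, and by Weyl's theorem the invariant tensors on $\cH$ are generated by $1$, $\nu$ and $\Delta$. So every invariant in $B^{\otimes I}$ is obtained from these using tensor products, multiplication and $\epsilon$. As $(A^1\otimes H)^{\Sp}=0$ we have $e=\chi\nu+c$ with $c\in A^2$, and then $\kappa_1=2\chi c$. Thus $\nu$ is a linear combination of $e$ and $\kappa_1$, and the identities above give surjectivity.

For injectivity let $\mathcal X\to\mathcal M_g$ be the universal curve, and $\mathcal O$ the local system given by the regular functions on $\Sp$. The algebras $S=H^*(\mathcal M_g;\mathcal O)$ and $T=H^*(\mathcal X;\mathcal O)$ have a residual action of $\Sp$. By Deligne's degeneration theorem they satisfy the hypotheses of Lemma \ref{lem:normal}, and the fibre powers have $H^*(\mathcal X^I;\mathcal O)=T^{\otimes_SI}$. By uniqueness $\epsilon$ is fibre integration, so $\Delta_I$ is pushforward along the diagonal and $e$ is the vertical Euler class. The classifying map $\tilde A\to S$ factors over $A$, as $H^1(\Gamma_g;H)=0$ \cite{MoritaJac}. We obtain a map
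\[(B^{\otimes I})^{\Sp}\lra H^*(\mathcal X^I;\bQ).\]
Looijenga \cite[Theorem 2.3]{Looijenga} has shown that, in the range of Harer stability, the target is the free $H^*(\mathcal M_g;\bQ)$-module on the images of the labelled partitions. This range includes the degrees $\leq\frac{2g-2}3$ \cite{Boldsen}, and in it the $\kappa_j$ are algebraically independent \cite{MoritaChar}.
\end{proof}

\section{The cotangent complex: starting the proof of Theorem \ref{thm:B}}

\subsection{A resolution by graphs}
The following construction is, up to conventions, the Chevalley--Eilenberg algebra of the dg Lie algebra $\GC_{(g)}$ of \cite{FNW}. It is the analogue for closed surfaces of the red and black graphs of \cite[Section 6.1]{KRW}. We include proofs in the form we need.

Let $P=\Sym(\ol\cH)$, which contains $\cH$. We call the factors of a monomial decoration the \emph{legs} of its vertex, and the \emph{total valence} of a vertex is its number of edges and legs. Write $[p]$ for the single vertex decorated by $p$. Let $R$ be the quotient of $\cF(P)$ by the ideal generated by
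\begin{enumerate}[(i)]
\item the elements $[p]-\int p$ for $p\in\Sym^{\leq2}(\ol\cH)$, where $p$ is multiplied out in $\cH$, and
\item the connected graphs having an edge and a vertex of total valence $\leq2$.
\end{enumerate}
This is a dg ideal. Indeed, a vertex $v$ as in (ii) persists in all terms of the differential but the following. If $v$ has two edges, their contractions cancel. If $v$ is a leaf decorated by $x\in\cH$, then contracting its edge cancels against cutting it, by (i) and the identity $\sum\langle x,\Delta'\rangle\Delta''=x$.

Thus $R$ is the free commutative algebra on the space $R_{\mathrm{conn}}$ of connected graphs with all total valences $\geq3$. The weight of a graph is the sum over its vertices of the positive numbers $\mathrm{val}(v)+|p_v|-2$. There is a map of dg algebras
\[\rho\colon R\lra\tilde A\]
which kills graphs having an edge, and sends $[p]$ to $\epsilon(p)$ computed in the universal Frobenius structure. It is a chain map because $\epsilon(pp')=\sum\epsilon(p\Delta')\epsilon(\Delta''p')$.

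\begin{proposition}\label{prop:resolution}
The map $\rho$ is a quasi-isomorphism in weight $\leq\frac g3$.
\end{proposition}

\begin{proof}
Grade $R$ by the number of edges. In $H_0(R)$ we have $[pp']=\sum[p\Delta'][\Delta''p']$, so the classes $[xyz]$ generate and satisfy \eqref{eq:assoc}. This gives an inverse to $H_0(R)\to\tilde A$.

For the higher homology, filter by the number $r$ of half-edges and legs in $H$. Only cutting with $\Delta^H$ preserves $r$, and this preserves every total valence. The associated graded is therefore a summand of a sum of Koszul complexes, those of the elements $\Delta^H_{vv'}$ with $v<v'$ in the algebras $(\Lambda^*H)^{\otimes n}$.

The number $r$ is at most three times the weight, so $r\leq g$. For $s\leq g$, Weyl's decomposition of $H^{\otimes s}$ into traceless tensors with copies of $\Delta^H$ inserted is a direct sum over the partial matchings of the factors. Hence in degrees $\leq g$ the algebra $(\Lambda^*H)^{\otimes n}$ is a free module over the polynomial ring on the $\Delta^H_{vv'}$ with $v\leq v'$. So the Koszul complexes have no higher homology for $r\leq g$.
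\end{proof}

\subsection{Linearisation}
Let $\cL=A\otimes_R\Omega_R=A\otimes R_{\mathrm{conn}}$, which is the module of indecomposables of the augmented $A$-algebra $A\otimes R$. Cutting a separating edge gives a product of two graphs, and this survives in $\cL$ only if one of them is a single vertex. So the differential of $\cL$ has three parts: $\dcon$, cutting a non-separating edge, and an operator $\dpr$ which \emph{prunes} a leaf. Pruning multiplies out the decoration of the leaf in $B=A\otimes\cH$, and attaches the result to its neighbour. Graphs with a vertex of total valence $\leq2$ are zero.

We grade all complexes in this section homologically by the number of edges. They are bounded below complexes of free graded $A$-modules, so quasi-isomorphisms between them are homotopy equivalences. We write $(-)^\vee=\Hom_A(-,A)$, and $H^i(\cL^\vee)_w$ for the classes supported on graphs with $i$ edges which lower weight by $w$.

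The trees span a subcomplex $\cT\subset\cL$. We treat it and its quotient separately.

\subsubsection{Graphs with loops}
The $A$-algebra $\cF(B)$ is also augmented by $\epsilon$. Its indecomposables are spanned by connected graphs, and have a differential with the same three parts. Contracting the edge at a leaf now cancels against pruning that leaf, so the graphs with a vertex of valence $\leq1$ span a subcomplex. Let $\cC$ be the quotient. It consists of connected graphs decorated by $B$ with all valences $\geq2$, and its differential is $\dcon+\dcut$ with all other graphs discarded.

Call a bivalent vertex \emph{plain} if it is decorated by $1$. The graphs with a plain vertex span a subcomplex of $\cC$, with quotient $\ol\cC$. The polygons all of whose vertices are plain span a smaller subcomplex $\cP$. The algebra map $A\otimes P\to B$ induces a chain map $\cL/\cT\to\ol\cC$.

The following combines the acyclicity of the locus of repeated markings \cite{CGP} with the usual removal of bivalent vertices \cite{Kontsevich,Willwacher}.

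\begin{proposition}\label{prop:loops}
The maps $\cL/\cT\to\ol\cC\leftarrow\cC/\cP$ are homotopy equivalences.
\end{proposition}

\begin{proof}
Using $B=A\otimes\cH$, regard $\cC$ as spanned by graphs with at most one leg at each vertex. Filter all three complexes by the number of legs plus three times the loop order. On the associated graded only $\dcon$ remains, and in $\cC$ a product of two legs becomes zero.

The kernel of the first map is now spanned by the graphs of positive loop order with two legs at the same vertex. As coinvariants for finite groups are exact, we may replace the labels of the legs by a numbering. For a partition $\pi$ of the legs, let $X_\pi$ be the subcomplex of graphs in which each block lies at one vertex. The kernel is the sum of the $X_\pi$ for those $\pi$ having a block $\beta$ with $|\beta|\geq2$. These subcomplexes are spanned by subsets of a basis and are closed under intersection, so by Mayer--Vietoris it suffices to show that each is acyclic.

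Call an edge \emph{special} if it ends in a leaf whose legs are exactly $\beta$, and filter $X_\pi$ by the number of other edges. The remaining differential contracts the special edge. It is a bijection from the graphs which have one to those which do not, with inverse given by moving $\beta$ to a new leaf. Here the old vertex retains total valence $\geq3$, because the graph has positive loop order and had no special edge. So $X_\pi$ is acyclic.

The kernel of the second map is spanned by the graphs having both plain and non-plain vertices. Filter it further by the number of non-plain vertices. These are joined by strings of plain vertices. If $\sigma_j$ denotes the string with $j$ edges, then each string contributes the complex
\[\bQ\sigma_1\xleftarrow{\ 0\ }\bQ\sigma_2\xleftarrow{\ \cong\ }\bQ\sigma_3\xleftarrow{\ 0\ }\bQ\sigma_4\xleftarrow{\ \cong\ }\cdots,\]
with $\sigma_1$ omitted if the two ends of the string agree. The summand spanned by the $\sigma_j$ with $j\geq2$ is acyclic. The associated graded is a sum of coinvariants, for finite groups, of tensor products in which this summand occurs at least once. It is therefore acyclic.
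\end{proof}

\subsubsection{Trees}\label{sec:trees}
Let $\cZ\subset\cT$ consist of the $\dcon$-cycles supported on trees with all total valences equal to $3$. It is preserved by $\dpr$: if $z\in\cZ$ then $\dcon\dpr z+\dpr^2z=0$, and only the second term is supported on such trees.

By Koszulness of the commutative operad \cite{GK}, the complex of trees with $n$ numbered legs under $\dcon$ has homology only in its top degree $n-3$. Filtering by the number of legs, we see that $\cZ\to\cT$ is a homotopy equivalence.

The dual $\cZ^\vee$ consists of trivalent trees modulo the IHX relation, with legs labelled by $(B/A)^\vee$, and its differential replaces a leg by a fork using the dual of the product. This is the normalised cyclic Harrison complex \cite{Kontsevich,HL}, in the following sense. Let $Y$ be $(B/A)^\vee$ shifted by one, and $L=\bigoplus_mL_m$ the free graded Lie $A$-algebra on $Y$. The normalised Harrison $m$-cochains of $B$ over $A$ with coefficients in $B^\vee\cong B$ are, up to shifts,
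\[B^\vee\otimes_AL_m=(Y\otimes_AL_m)\oplus(1^\vee\otimes L_m).\]
Summing over the choices of a root identifies the part of $\cZ^\vee$ with $i$ edges with
\begin{equation}\label{eq:cyclic}
\ker\big([-,-]\colon Y\otimes_AL_m\lra L_{m+1}\big),\qquad m=i+2.
\end{equation}
These are the cyclically invariant cochains. The differential becomes the signed sum over all ways of multiplying two cyclically adjacent arguments, which is the Hochschild differential.

\subsection{Relation to the deformation complex}
Let $N=\lfloor g/3\rfloor$ and $\fn=\fu/\fu({>}N)$, and let $\fa$ be the abelian Lie algebra on $H$ in weight $1$. Put $C'=C^*(\fn\times\fa)$, and let $R'\subset R$ be the subalgebra on the generators of weight $\leq N$.

By Theorem \ref{thm:koszul} and Propositions \ref{prop:universal} and \ref{prop:resolution}, both $C'$ and $R'$ map to $\tilde A$ by surjective quasi-isomorphisms in weight $\leq N$. Lifting generators in order of weight gives a map
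\[\varphi\colon C'\lra R'\]
over $\tilde A$. By induction on weight, using the filtration by word length, $\varphi$ is a quasi-isomorphism on indecomposables in weight $\leq N$. There are no other indecomposables, so $\varphi$ is a quasi-isomorphism.

\begin{proposition}\label{prop:compare}
If $i=k+w-1\geq1$ and $2i+6\leq N$, then $H^k(\Def(\fu))_w\cong H^i(\cL^\vee)_w$.
\end{proposition}

\begin{proof}
Let $\cL'=A\otimes_{R'}\Omega_{R'}\subset\cL$. The map $\varphi$ gives an equivalence
\[(\cL')^\vee\simeq\Der(C',A)=(A\otimes\fn)\oplus(A\otimes\fa),\]
under which weight $m$ in the Lie algebra corresponds to $m-1$ edges. As $1\leq i\leq N-2$, we get $H^i((\cL')^\vee)_w\cong H^k(\Def(\fu))_w$.

A generator of $\ol\cC$ with $j$ edges has weight $\leq2j$. A generator of $\cZ$ with $j$ edges has $j+3$ legs, so has weight $\leq2j+4$. Applying $\bQ\otimes_A-$ to the equivalences above, we find that $H_j(R_{\mathrm{conn}})$ vanishes in weight $>2j+4$. Now $\cL/\cL'$ is filtered by the complexes $A\otimes R_{\mathrm{conn}}(m)$ for weights $m>N\geq 2(i+1)+4$. So it is exact in degrees $\leq i+1$, and hence so is its dual. Thus $H^i(\cL^\vee)\cong H^i((\cL')^\vee)$.
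\end{proof}

\section{Coloured graphs: finishing the proof of Theorem \ref{thm:B}}

A cochain in $\cC^\vee$ assigns to each oriented graph $G$ an element of $B^{\otimes V(G)}$, compatibly with isomorphisms. We call the degree $q$ of this element the \emph{tensor degree}. For a cochain of weight $w$ on graphs with $i$ edges we have $q=2i-w$. The differential raises $q$ by $2$. It is the sum of the dual of $\dcon$, which applies the coproduct at a vertex, and the dual of $\dcut$, which multiplies by $\Delta_{vv'}$. By coassociativity and \eqref{eq:euler}, the formula
\[\iota(b\otimes\gamma)(G)=\gamma(G)\,\Delta_{V(G)}(b)\]
defines an injective chain map $\iota\colon(B\otimes\GC_2^{\geq2},\delta+e\nabla)\to\cC^\vee$.

\begin{proposition}\label{prop:colour}
The cokernel $\cQ$ of $\iota$ has no cohomology in tensor degree $q$ if $g\geq6q+4$.
\end{proposition}

\begin{proof}
The filtration by loop order is finite for each number of edges, so we may drop the dual of $\dcut$ from the differential.

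Every irreducible representation in the degree $q$ part of a tensor power of $B$ occurs in $H^{\otimes J}$ for some set $J$ with $|J|\leq3q$. The complex $\cQ\otimes H^{\otimes J}$ is a summand of $\cQ\otimes\cH^{\otimes J}=\cQ\otimes_AB^{\otimes J}$. It therefore suffices to show that $(\cQ\otimes_AB^{\otimes J})^{\Sp}$ has no cohomology in tensor degree $q+|J|$. This only involves tensor degrees $\leq4q+2\leq\frac{2g-2}3$. By Proposition \ref{prop:invariants} we may replace $(B^{\otimes V(G)\sqcup J})^{\Sp}$ by $\Pi(V(G)\sqcup J)$, and we will show that the resulting complex is acyclic.

Call the block containing a vertex its \emph{colour}. The coproduct replaces a vertex by two vertices of the same colour, and changes nothing else. The image of $\iota$ is spanned by the partitions in which all vertices have the same colour. So our complex is $\bQ[\kappa_1,\kappa_2,\ldots]$ tensored with the graded dual of the following chain complex. It is spanned by connected graphs with all valences $\geq2$, together with a labelled partition of $V(G)\sqcup J$ in which the vertices have at least two colours. Its differential $\partial$ is the signed sum of the contractions of those edges whose ends have the same colour.

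Call the other edges \emph{mixed}. Their number $r$ is preserved by $\partial$, and $r>0$ because $G$ is connected. Let $x$ be a half of a mixed edge, attached to the vertex $v$. Define $h_xG$ by attaching $x$ instead to a new vertex of the same colour as $v$, and joining this vertex to $v$ by a new edge, placed first in the ordering. Put $h=\sum_xh_x$. This commutes with isomorphisms of coloured graphs, so it is well defined.

Contracting the new edge of $h_xG$ gives back $G$. Contracting any other unmixed edge $f$ gives $h_x(G/f)$, with the opposite sign to that in $h\partial G$. Hence
\[\partial h+h\partial=2r\cdot\mathrm{id},\]
and the complex is acyclic.
\end{proof}

The Hochschild $m$-cochains of $B$ over $A$ with coefficients in $B$ form the module $B^{\otimes(m+1)}$, so they too have a tensor degree.

\begin{proposition}\label{prop:hochschild}
If $m\geq1$ and $g\geq6q+4$, then $HH^m(B/A;B)$ vanishes in tensor degree $q$. So does Harrison cohomology.
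\end{proposition}

\begin{proof}
The Hochschild complex is obtained as above, with the dual of $\dcon$ as its differential, from polygons with a base vertex and a direction. Here polygons with one or two edges are allowed. The elements $\Delta_{\{0,\ldots,m\}}(b)$ form the complex of a constant cosimplicial object, which has no cohomology for $m\geq1$. The previous proof applies to the quotient, with $h_x$ leaving the base vertex where it is. Finally, Harrison cohomology is a summand of Hochschild cohomology in characteristic zero \cite[Section 4.5]{Loday}.
\end{proof}

\begin{corollary}\label{cor:trees}
If $i\geq1$ and $g\geq6(2i+4-w)+4$, then $H^i(\cT^\vee)_w=0$.
\end{corollary}

\begin{proof}
We compare cyclic and ordinary Harrison cohomology as in \cite{HL}, using the notation of Section \ref{sec:trees}. A cocycle $z\in\cZ^\vee$ of this type is a Harrison $m$-cocycle, with $m=i+2\geq3$ and tensor degree $2i+4-w$. So $z=dy$ for some $y\in B^\vee\otimes_AL_{m-1}$.

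If $y'\in Y\otimes_AL_j$, then the $1^\vee$-component of $dy'$ comes from the two outer terms of the Hochschild differential, and is the bracket of $y'$ up to sign. The bracket $Y\otimes_AL_{m-2}\to L_{m-1}$ is onto, so after changing $y$ by a coboundary we have $y\in Y\otimes_AL_{m-1}$. The bracket of $y$ is then the $1^\vee$-component of $z$, which is zero. By \eqref{eq:cyclic}, $y\in\cZ^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $i=k+w-1\geq1$. The hypothesis gives $N\geq2w+4k+6\geq2i+6$, so by Proposition \ref{prop:compare} we must compute $H^i(\cL^\vee)_w$. It also gives $g\geq6q+4$ for all $q\leq2i+4-w=w+2k+2$, so the results of this section apply.

By Proposition \ref{prop:loops} there is an exact sequence
\[H^{i-1}(\cT^\vee)_w\lra H^i((\cC/\cP)^\vee)_w\lra H^i(\cL^\vee)_w\lra H^i(\cT^\vee)_w.\]
The last term vanishes by Corollary \ref{cor:trees}. If $i\geq2$ then so does the first. If $i=1$ then the second term vanishes, as $\cC$ contains no graph with one edge. In both cases the middle map is an isomorphism.

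The composition of $\iota$ with the restriction $\cC^\vee\to\cP^\vee$ applies $\epsilon$ to the coefficients of the polygons. It is onto, and its kernel is $\cK$. So there is a short exact sequence
\[0\lra\cK\lra(\cC/\cP)^\vee\lra\cQ\lra0.\]
By Proposition \ref{prop:colour}, $H^i((\cC/\cP)^\vee)_w$ is the cohomology of $\cK$ in weight $w$ on graphs with $i$ edges. In $\cK$ the degree and the weight add up to the number of edges, so this is $H^{k-1}(\cK)_w$.
\end{proof}

\begin{remark}\label{rem:formula}
On the subcomplex $B\otimes\GC_2\subset\cK$ the comparison is given by a formula. The element $b\otimes\gamma$ corresponds to the derivation $R\to A$ sending a connected graph $G$ with decorations $p_v$ to $\pm\gamma(G)\,\epsilon(b\prod_vp_v)$.
\end{remark}

\section{Applications}

\subsection{Cohomology in low degrees}

\begin{corollary}\label{cor:low}\
\begin{enumerate}[(i)]
\item The centre of $\fu$ vanishes in weight $\leq\frac g6-3$.
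\item For $1\leq w\leq\frac g6-5$ we have $\Out(\fu)_w\cong(\grt_1)_w$, with trivial $\Sp$-action.
\item For $0\leq w\leq\frac g6-7$ we have
\[H^2(\Def(\fu))_w\cong\begin{cases}\Lambda^3H\otimes(\grt_1)_{w+1}&\text{if $w$ is odd,}\\ \ker\big(\nabla\colon H^1(\GC_2)_w\to H^0(\GC_2)_{w+2}\big)&\text{if $w$ is even.}\end{cases}\]
\end{enumerate}
\end{corollary}

\begin{proof}
Filter $\cK$ by loop order. By Theorem \ref{thm:willwacher} the first page is $B\otimes H^*(\GC_2)$, together with polygons in degrees $\geq3$, and it vanishes in negative degrees. The $r$th differential raises the degree in $B$ by $2r$, and the first is $e\nabla$. So the only differential which can leave total degree $\leq1$ is
\[e\nabla\colon H^1(\GC_2)\lra B^2\otimes H^0(\GC_2).\]
As $e\neq0$ and $B^1=\Lambda^3H$, Theorem \ref{thm:B} gives everything but weight $1$ in (i). That case holds because $\fu(1)$ is irreducible and $\fu(2)\neq0$.
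\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
We will show that $\Out(\fu)\cong\fsp_{2g}\times\grt$ as Lie algebras in weight $\leq\frac g6-5$. There are no derivations of negative weight, so we may assume $g\geq30$.

\subsubsection{Weight zero}
By quadratic duality, derivations of $\fu$ of weight $0$ correspond to derivations $\theta$ of $A$ of degree $0$. The failure of $\theta\otimes\mathrm{id}$ to be a derivation of $B=A\otimes\cH$ is a Hochschild $2$-cocycle of tensor degree $4$. It is a coboundary by Proposition \ref{prop:hochschild}, so $\theta$ extends to a derivation $\tilde\theta$ of $B$.

This induces a derivation $X$ of $\cH$, which multiplies $\nu$ by some $\lambda$ and acts on $H$ by an element of $\fsp_{2g}\oplus\bQ$. The map $\epsilon\tilde\theta-\theta\epsilon$ is $A$-linear of degree $-2$, so it equals $\lambda\epsilon$. Since $\tilde\theta a-Xa\in A^1$ for $a\in H$, pairwise orthogonal $a,b,c\in H$ satisfy
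\[\theta\epsilon(abc)=\epsilon\big((Xa)bc+a(Xb)c+ab(Xc)\big)-\lambda\epsilon(abc).\]
The elements $\epsilon(abc)$ of this kind span $A^1$. Thus $\Out(\fu)_0=\fsp_{2g}\times\bQ$.

\subsubsection{The Lie bracket}
Let $u$ have degree $2$. Merkulov and Willwacher \cite{MW} show that $(\GC_2[u],\delta+u\nabla)$ is a dg Lie algebra with $H^0\cong\grt_1$. Its bracket is the commutator of the insertion product
\[(\gamma_1\circ\gamma_2)(G)=\sum_{J\subset V(G)}\pm\gamma_2(G|_J)\,\gamma_1(G/J),\]
where $G|_J$ is the induced subgraph and $G/J$ is obtained by collapsing it. Let $\tilde e=\sum\Delta'\Delta''\in P$. For any function $\gamma$ on connected graphs, define a derivation of $\cF(P)$ by
\[\theta_{u^j\gamma}(G)=\sum_{J\subset V(G)}\pm\gamma(G|_J)\,G/J.\]
Here the new vertex is decorated by $\tilde e^j\prod_{v\in J}p_v$, and the sign is that of moving the edges of $G|_J$ to the front.

In the commutator of two such derivations the terms collapsing disjoint subgraphs cancel, and the nested terms give the bracket above. The operator $\dcon$ is the derivation associated to the graph with one edge, so the commutator with it corresponds to $\delta$. In the commutator with $\dcut$ only the terms cutting an edge inside $J$ remain. These contribute a factor $\tilde e$, and so correspond to $u\nabla$. If $\gamma\in\GC_2$, then $J$ contains no vertex of valence $\leq2$, so $\theta_{u^j\gamma}$ preserves the ideal defining $R$. As $H^0(\GC_2[u])$ lies in positive weight, its classes act by derivations which lower weight, and these preserve $R'$.

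A quasi-isomorphism of cofibrant commutative dg algebras induces an isomorphism of Lie algebras on the cohomology of their derivations \cite{BL}. Applying this to $\varphi$, we obtain maps of Lie algebras in positive weight
\[\grt_1\lra H^0(\Der(R'))\cong H^0(\Der(C'))\cong\Out(\fn\times\fa)\lra\Out(\fn).\]
The last map is restriction, which is defined because a derivation of positive weight takes values in $\fn$. As $\fu$ is quadratic, $\Out(\fu)\to\Out(\fn)$ is an isomorphism in weight $\leq N-2$.

The projection of $\theta_{u^j\gamma}(G)$ to $A$, for connected $G$, only involves the term $J=V(G)$. It is therefore the cochain attached to $e^j\otimes\gamma$ in Remark \ref{rem:formula}. So the composition above is the isomorphism of Corollary \ref{cor:low} (ii), which thus preserves brackets. Its image commutes with $\fsp_{2g}$, and this determines $\Out(\fu)$.

\subsubsection{Passing to $\fg_g$}
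By Whitehead's lemma, a derivation of $\fg_g=\fsp_{2g}\ltimes\fu$ may be changed by an inner one so as to vanish on $\fsp_{2g}$. It is then an equivariant derivation of $\fu$, and it is inner in $\fg_g$ exactly when it is inner in $\fu$. Thus $\Out(\fg_g)=\Out(\fu)^{\Sp}$, and Theorem \ref{thm:A} follows.\qed

\subsection{Variants}

\begin{corollary}\label{cor:variants}
In weight $\leq\frac g6-5$ we have $\Out(\fu_g^1)\cong\fsp_{2g}\times\grt$, and $\Out(\ft_g)$ is an extension of $\fsp_{2g}\times\grt$ by a copy of $V_{1^3}$ in weight $1$.
\end{corollary}

\begin{proof}
Let $0\leq w\leq\frac g6-5$. A derivation of $\fu^1$ of weight $w$ induces a map from the abelianisation of $\fp$ to the centre of $\fu$. This vanishes by Corollary \ref{cor:low} (i), so the derivation descends to $\fu$. To see that this gives an isomorphism on outer derivations, consider the exact sequence
\[0\lra B\otimes\fp\lra B\otimes\fu^1\lra\cH\otimes\Def(\fu)\lra0.\]
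In weight $w$ the first cohomology of the middle term is $\Out(\fu^1)_w$, and that of the right term is $\Out(\fu)_w$, again because the centre vanishes. The map $A\otimes_{C^*(\fu)}C^*(\fu^1)\to B$ is a cofibrant resolution over $A$, since it reduces to $C^*(\fp)\to\cH$. So the left term computes the Harrison cohomology of $B$ over $A$, with $B^k\otimes\fp(k+w)$ corresponding to $(k+w)$-cochains of tensor degree $w+2k$. This vanishes for $k=1,2$ by Proposition \ref{prop:hochschild}.

The kernel $\bQ$ of $\ft_g\to\fu$ has weight $2$. Derivations preserve the centre, so by Corollary \ref{cor:low} (i) those of weight $w$ descend to $\fu$. Those which induce zero form $\Hom(\ft_g(1),\bQ)\cong V_{1^3}$, and no non-zero one is inner. Conversely, $\fsp_{2g}\times\bQ$ acts on $\ft_g$, and the obstruction to lifting a derivation of weight $w>0$ lies in $H^2(\fu)_{2-w}=0$.
\end{proof}

We have not tried to optimise the ranges. Our method does need some range, as both Koszulness and Proposition \ref{prop:invariants} are only available stably.

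\begin{question}
Is there a genus $g$ for which $\Out(\fg_g)\cong\grt$ in all weights?
\end{question}

\end{document}
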